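\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation and conventions}
\numberwithin{equation}{section}

\def\k{\Bbbk}
\def\C{\mathbb{C}}
\def\g{\mathfrak{g}}
\def\ut{\mathfrak{ut}}
\def\CH{\mathscr{H}}
\def\CI{\mathscr{I}}
\def\CJ{\mathscr{J}}
\def\CM{\mathscr{M}}
\def\CY{\mathscr{Y}}
\def\eps{\varepsilon}
\def\tet{\vartheta}
\def\hchi{\widehat{\chi}}
\def\hxi{\widehat{\xi}}
\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{The representation growth of the finite unitriangular groups}
\author{Claude}
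\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $n$ and $e$, and in every characteristic, we determine up to a factor independent of $q$ the number of irreducible characters of the unitriangular group $\UT_n(\mathbb F_q)$ whose degree is at most $q^e$. It is $q^{M(n,e)}$, where $M(n,e)$ is the maximum of $\sum b_ib_{i+1}-\sum\binom{b_i}{2}$ over the compositions $b$ of $n$ with $\sum\binom{b_i}{2}\le e$. It follows that, for large $q$, the sum $\sum_\chi\chi(1)^{-s}$ equals $q^{\gamma(s)n^2+O(n)}$, where $\gamma$ is an explicit function with infinitely many corners, which vanishes exactly for $s\ge1$. For the Sylow $p$-subgroups of the symplectic, orthogonal and unitary groups in odd characteristic $p$, we prove that the same sum equals $q^{\gamma(s)n^2/2+O(n^{5/3})}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\k$ be a finite field with $q$ elements and characteristic $p$, and let $\UT_n(\k)$ be the group of $n\times n$ upper unitriangular matrices over $\k$. The classification of its irreducible characters is a wild problem. Supercharacter theories were devised to get around this: by C.~Andr\'e \cite{And1} for $\UT_n(\k)$, by P.~Diaconis and I.M.~Isaacs \cite{DI} for algebra groups, and by Andr\'e, P.~Freitas and A.M.~Neto \cite{AFN} for the fixed point subgroups of involutive algebra groups, among which are the Sylow $p$-subgroups of the classical groups. These theories sort the irreducible characters into families. They leave open the most basic quantitative question, namely how many irreducible characters there are of a given size.

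By \cite{Isa2}, the character degrees of $\UT_n(\k)$ are powers of $q$. Let $N_{n,e}(q)$ be the number of irreducible characters of degree $q^e$. These numbers have been studied since the work of G.I.~Lehrer \cite{Leh}, and their sum since that of G.~Higman \cite{Hig}. They are known for $n\le13$ \cite{Evs}, for $e\le8$ \cite{Mar1}, and for the three largest degrees \cite{Le}. The closest earlier work is that of M.Y.~Lim \cite{Lim}, who found the leading term of $N_{n,e}(q)$ as $q\to\infty$ for the top quarter of the exponents (roughly, $e\ge3n^2/16$), and also for $e\le n/2-1$ provided that $p\ge n$. The range in between was left open there. For the total number of irreducible characters, the exponent of $q$ is at least $\lfloor n(n+6)/12\rfloor$ (see \cite[Proposition~1.4]{Lim}), and A.~Soffer \cite{Sof} showed that it is at most $(7/64+o(1))n^2$.

The purpose of this paper is to determine the whole growth function
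$$R_{n,e}(q)=\big|\{\chi\in\irr(\UT_n(\k))\colon\chi(1)\le q^e\}\big|.$$
For a composition $b=(b_1,b_2,\dots)$ of $n$, we put $a(b)=\sum_ib_ib_{i+1}$ and $c(b)=\sum_i\binom{b_i}2$, and we define
\begin{equation}\label{eq:M}
M(n,e)=\max\{a(b)-c(b)\colon b\text{ a composition of }n,\ c(b)\le e\}.
\end{equation}
Our main result (Theorem~\ref{thm:main}) asserts that
$$q^{M(n,e)}\le R_{n,e}(q)\le C_n\,q^{M(n,e)}$$
for all $n$, all $e\ge0$ and all $q$, where $C_n$ depends only on $n$.

The maximum \eqref{eq:M} can be evaluated for large $n$. The answer is best expressed through the zeta function $\zeta_G(s)=\sum_{\chi\in\irr(G)}\chi(1)^{-s}$. For $0\le s<1$, write $1+s=2\cos\theta$ with $0<\theta\le\pi/3$, let $m=\lfloor2\pi/\theta\rfloor$, and set
\begin{equation}\label{eq:gamma}
\gamma(s)=\frac{1-\cos\theta}{m-\tan(m\theta/2)\cot(\theta/2)};
\end{equation}
for $s\ge1$, set $\gamma(s)=0$. We prove in Theorem~\ref{thm:shape} that, if $q$ is large in terms of $n$, then
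$$\zeta_{\UT_n(\k)}(s)=q^{\gamma(s)n^2+O(n)}\qquad\text{and}\qquad R_{n,e}(q)=q^{\Lambda(e/n^2)n^2+O(n)},$$
where
\begin{equation}\label{eq:Lambda}
\Lambda(\eps)=\inf_{0\le s\le1}\big(\gamma(s)+s\eps\big).
\end{equation}
The function $\Lambda$ also governs the individual numbers $N_{n,e}(q)$ for all $e\le n^2/8$. The single value $\gamma(0)=1/12$ corresponds to Higman's problem on the size of the class number. In Theorem~\ref{thm:classical} we show that the groups of classical type studied in \cite{AFN} obey the same law for the zeta function, with $\gamma/2$ in place of $\gamma$.

Kirillov's orbit method is not available to us, since it fails for $\UT_n(\k)$ when $p$ is small \cite{Mar2}. Instead, we compare characters with conjugacy classes in three steps. Firstly, an irreducible character of small degree is non-zero at some matrix with long Jordan blocks. This is essentially a consequence of N.~Kawanaka's theory of generalised Gelfand--Graev characters \cite{Kaw}, but we give a short direct proof. Secondly, if an irreducible character is non-zero at one point of a Zariski open set, then that set carries most of its norm. Here we use the idea that such characters come from perverse sheaves (see M.~Boyarchenko \cite{Boy2}); what we need, and prove, is that the sheaves can be chosen with bounded complexity in the sense of W.~Sawin \cite{Saw}. Thirdly, we count conjugacy classes according to their Jordan type (a stratification also used in \cite{Sof}), removing one Jordan block at a time.

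We stress that the constant $C_n$ is not made explicit. Thus our results give the exact power of $q$ for each $n$, but they give no sharp upper bound when $q$ is fixed and $n\to\infty$. They also say nothing about whether $N_{n,e}(q)$ is a polynomial in $q$.

\begin{notation}
Let $\CJ$ be a finite-dimensional nilpotent $\k$-algebra, and let $P=1+\CJ$. Several of our results apply to both of the following situations.
\begin{enumerate}
\item[(A)] $G=P$, $\g=\CJ$, and $\Phi(x)=1+x$.
\item[(B)] $p$ is odd, and $\sigma$ is an involution of $\k\cdot1+\CJ$ which preserves $\k$ and $\CJ$. As in \cite{AFN}, it acts on $P$ by $g^\sigma=\sigma(g^{-1})$ and on $\CJ$ by $x^\sigma=-\sigma(x)$. Here $G=C_P(\sigma)$ and $\g=C_\CJ(\sigma)$ are the sets of fixed points, and $\Phi(x)=(1+x/2)(1-x/2)^{-1}$.
\end{enumerate}
We write $\k^\sigma$ for the fixed field of $\sigma$; in (A), we agree that $\sigma$ acts trivially on everything. In both cases $\Phi\colon\g\to G$ is a bijection which commutes with conjugation.

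Let $V=\k^n$ have standard basis $e_1,\dots,e_n$, and let $V_i$ be the span of $e_1,\dots,e_i$. For $I\subseteq\{1,\dots,n\}$, let $\k^I$ be the span of the $e_i$ with $i\in I$, and let $\ut_I$ be the algebra of strictly upper-triangular operators on $\k^I$. We write $\ut_n$ when $\k^I=V$.

A \emph{module} is a finite-dimensional vector space together with a nilpotent operator $x$. If $x$ has Jordan type $\mu=(\mu_1\ge\mu_2\ge\cdots)$, a partition of $n$, then $\mu'$ denotes the conjugate partition, $m_j$ denotes the number of parts equal to $j$, and
$$\beta(x)=\beta(\mu)=\sum_r(r-1)\mu_r=\sum_j\binom{\mu'_j}2.$$
The endomorphism algebra of the module has dimension $n+2\beta(x)$. By taking a non-zero minor of maximal size of $\operatorname{ad}x$, we obtain the following fact.
\begin{enumerate}
\item[$(\ast)$] For every $x\in\ut_n$ there is a polynomial $F$ on $\ut_n$, of degree at most $n^2$, such that $F(x)\ne0$ and such that $F(y)\ne0$ implies $\beta(y)\le\beta(x)$.
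\end{enumerate}
The phrase ``for large $q$'' means for $q\ge q_0(n)$, with no condition on $p$. Implied constants are absolute unless stated otherwise.
\end{notation}

\section{Character degrees}\label{sec:degrees}

In this section we state the main theorem and derive its asymptotic consequences. We begin with the lower bound, which is a standard construction (compare \cite{Hig,Roh}). For a composition $b$ of $n$, let $\mathfrak n_b\subseteq\ut_n$ be the ideal of matrices whose diagonal blocks, of sizes $b_1,b_2,\dots$, are zero.

\begin{proposition}\label{prop:lower}
For every composition $b$ of $n$, the group $\UT_n(\k)$ has at least $q^{a(b)-c(b)}$ irreducible characters of degree at most $q^{c(b)}$.
\end{proposition}

\begin{proof}
The normal subgroup $1+\mathfrak n_b$ has index $q^{c(b)}$, and it has the abelian quotient $\mathfrak n_b/\mathfrak n_b^2$ of order $q^{a(b)}$. Its linear characters therefore fall into at least $q^{a(b)-c(b)}$ orbits. Over each orbit there is an irreducible character, whose degree is at most the index, and distinct orbits give distinct characters.
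\end{proof}

The main theorem says that this construction cannot be improved.

\begin{theorem}\label{thm:main}
For every $n$ there is a constant $C_n$ such that
$$q^{M(n,e)}\le R_{n,e}(q)\le C_n\,q^{M(n,e)}$$
for all integers $e\ge0$ and all prime powers $q$.
\end{theorem}

The upper bound is proved in Section~\ref{sec:proof}, after the preparations of Sections~\ref{sec:classes} and~\ref{sec:values}. Notice that, whenever $M(n,e)>M(n,e-1)$, the number $N_{n,e}(q)$ itself has order $q^{M(n,e)}$ for large $q$.

We now evaluate $M(n,e)$. Let $\Delta$ be the set of finite sequences of non-negative real numbers with sum $1$. For $b\in\Delta$, put
$$\eps(b)=\tfrac12\sum_ib_i^2\qquad\text{and}\qquad Q_s(b)=a(b)-(1+s)\eps(b).$$
Clearly $Q_1\le0$. Part (1) of the next lemma is closely related to Lhuilier's isoperimetric inequality for polygons with prescribed angles.

\begin{lemma}\label{lem:iso}
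\begin{enumerate}
\item For $0\le s<1$, the maximum of $Q_s$ on $\Delta$ is $\gamma(s)$, and it is attained at a palindromic sequence.
\item For $0<\eps\le1/8$, there is $b\in\Delta$ with $\eps(b)=\eps$ and $a(b)-\eps=\Lambda(\eps)$.
\item $\Lambda$ is strictly increasing on $[0,1/8]$, and $\Lambda(\eps)=1/12$ for $\eps\ge1/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\theta$ and $m$ be as in \eqref{eq:gamma}, and write $(Lb)_i=b_{i-1}+b_{i+1}-2b_i\cos\theta$. For $2\le l\le m$, the numbers
$$u_i=\cos\big((i-l/2)\theta\big)-\cos(l\theta/2)\qquad(0<i<l)$$
are positive, and their sum is $\sin(l\theta/2)\cot(\theta/2)-l\cos(l\theta/2)$. With $u_0=u_l=0$, they satisfy $(Lu)_i=-2(1-\cos\theta)\cos(l\theta/2)$. Let $b(\theta,l)\in\Delta$ be proportional to $u$. Since $2Q_s(b)=\sum_ib_i(Lb)_i$, the value $Q_s(b(\theta,l))$ is positive exactly when $l\theta>\pi$, and it then equals $(1-\cos\theta)/D_l$, where
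$$D_l=l+\tan(\pi-l\theta/2)\cot(\theta/2).$$
The tangent is superadditive on $[0,\pi/2)$, so $D_l\ge D_{l+1}$ for $\pi/\theta<l<m$. The largest of these values is therefore $Q_s(b(\theta,m))=\gamma(s)>0$.

Now let $b$ maximise $Q_s$ among the sequences of some fixed length at least $m$. Its support is an interval, since otherwise we could increase $Q_s$ by closing a gap. Say that the support is $0<i<l$; then $l\ge3$ because $Q_s(b)>0$. The vector $v_i=\sin(2\pi i/l)$ has sum zero, and $Q_s(v)=(\cos(2\pi/l)-\cos\theta)\sum v_i^2$. By maximality this is not positive, and hence $l\le m$. Also by maximality, $(Lb)_i$ is constant on the support, with value $2Q_s(b)$. The same is true for $b(\theta,l)$. As $L$ is symmetric, pairing the two sequences gives $Q_s(b)=Q_s(b(\theta,l))\le\gamma(s)$.

(2) For $\theta=2\pi/m$ and $0\le\alpha\le\theta/2$, the sequence
\begin{equation}\label{eq:phase}
b_i=\frac1m\Big(1-\frac{\cos(i\theta+\alpha)}{\cos\alpha}\Big)\qquad(0<i<m)
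\end{equation}
lies in $\Delta$ and satisfies $(Lb)_i=2(1-\cos\theta)/m$, so it maximises $Q_s$. It equals $b(\theta,m)$ for $\alpha=0$ and $b(\theta,m-1)$ for $\alpha=\theta/2$, and it has $\eps(b)=(2+\sec^2\alpha)/4m$. These families, for $m\ge7$, join the maximisers found in (1) into a continuous path. The path starts at $b(\pi/3,6)$, where $\eps(b)=1/8$, and it passes through points with $\eps(b)=3/4m$ for all $m\ge6$. Hence every $\eps\in(0,1/8]$ is $\eps(b)$ for a maximiser $b$ of some $Q_s$. For $0\le t\le1$ we have $a(b)-\eps=Q_t(b)+t\eps\le\gamma(t)+t\eps$, with equality for $t=s$. Thus $a(b)-\eps=\Lambda(\eps)$.

(3) The function $\Lambda$ is concave, non-decreasing, and at most $\gamma(0)=1/12$, and the proof of (2) gives $\Lambda(1/8)=1/12$. Let $\eps<1/8$. For small $s>0$, the maximiser $b=b(\theta,6)$ has $\eps(b)>\eps$, and so $\Lambda(\eps)\le Q_0(b)-s\eps(b)+s\eps<1/12$. The result follows by concavity.
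\end{proof}

\begin{remark}
The families \eqref{eq:phase} show that $\gamma$ has a corner at $s_m=2\cos(2\pi/m)-1$ for every $m\ge7$. Correspondingly, $\Lambda$ is linear of slope $s_m$ between $3/4m$ and $(2+\sec^2(\pi/m))/4m$.
\end{remark}

If $b$ is a composition of $n$, then $a(b)-(1+s)c(b)=n^2Q_s(b/n)+(1+s)n/2$. Therefore
\begin{equation}\label{eq:Mbound}
M(n,e)\le\gamma(s)n^2+se+(1+s)n/2\qquad(0\le s\le1).
\end{equation}
For $s=0$, this and Theorem~\ref{thm:main} bound the class number of $\UT_n(\k)$ by $C_nq^{\lfloor n(n+6)/12\rfloor}$, in agreement with the lower bound quoted in the introduction. In general, we obtain the following.

\begin{theorem}\label{thm:shape}
For large $q$, we have:
\begin{enumerate}
\item $\log_qR_{n,e}(q)=\Lambda(e/n^2)\,n^2+O(n)$ for all $e\ge0$;
\item $\log_q\zeta_{\UT_n(\k)}(s)=\gamma(s)\,n^2+O(n)$ for all $s\ge0$;
\item $\log_qN_{n,e}(q)=\Lambda(e/n^2)\,n^2+o(n^2)$ as $n\to\infty$, uniformly for $0\le e\le n^2/8$.
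\end{enumerate}
\end{theorem}

\begin{proof}
All three upper bounds follow from Theorem~\ref{thm:main} and \eqref{eq:Mbound}. Given $b\in\Delta$, take the non-zero numbers $\lfloor nb_i\rfloor$ and append parts equal to $1$ to obtain a composition $B$ of $n$. Then $c(B)\le\eps(b)n^2$ and $a(B)\ge a(b)n^2-2n$. The lower bounds in (1) and (2) now follow from Proposition~\ref{prop:lower} and Lemma~\ref{lem:iso}; they are trivial for $e=0$ and for $s\ge1$.

For (3), fix $0<\delta<1/8$, and put $n'=\lfloor(1-\delta)n\rfloor$ and $e_1=\min(e,\lfloor n'^2/8\rfloor)$. Let $e'$ be minimal with $M(n',e')=M(n',e_1)$. Then $N_{n',e'}(q)\ge\frac12q^{M(n',e_1)}$ for large $q$, and $M(n',e_1)=(\Lambda(e/n^2)+O(\delta))n^2$ for large $n$. Since $\Lambda$ is continuous and strictly increasing on $[0,1/8]$, we have $e_1-e'=o(n^2)$. Thus $0\le e-e'\le\delta n^2/4+o(n^2)$.

It remains to adjust the degree. The elementary character of $\UT_{r+2}(\k)$ attached to the corner entry has degree $q^r$, and it restricts irreducibly to the Heisenberg group formed by the first row and the last column. Gallagher's Theorem then gives $N_{r+2,d+r}(q)\ge N_{r,d}(q)$. Applying this at most $\delta n/3$ times, we reduce the deficit $e-e'$ to a non-negative number less than $n$. By \cite{Hup}, some $\UT_l(\k)$ with $l=O(\sqrt n)$ has irreducible characters of all degrees $q^d$ with $d<n$. Since $\UT_r(\k)\times\UT_l(\k)$ is a quotient of $\UT_n(\k)$ when $r+l\le n$, we get $N_{n,e}(q)\ge N_{n',e'}(q)$ for large $n$.
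\end{proof}

\section{Conjugacy classes}\label{sec:classes}

In this section $\CJ=\ut_n$. We count the conjugacy classes of a given Jordan type, with a weight which takes account of the Jordan blocks of size one. For $x\in\g$, put
$$S(x)=\ker x/(\ker x\cap\im x).$$
Let $C^0_G(x)$ be the subgroup of the centraliser $C_G(x)$ which acts trivially on $S(x)$, and define
$$\omega(x)=\frac{|C_G^0(x)|}{|C_G(x)|},\qquad w_G(\mu)=\sum_x\omega(x),$$
where the sum runs over representatives of the $G$-orbits of Jordan type $\mu$ in $\g$. The first lemma shows that little is lost by using these weights. The substitution in its proof is familiar from the study of commuting varieties \cite{Bar}.

\begin{lemma}\label{lem:pairs}
In either of the situations \textup{(A)} and \textup{(B)}, for large $q$ we have
$$\frac1{|G|}\sum_{x\in\g,\ \beta(x)\le e}|C_G(x)|\le2\sum_{\beta(\mu)\le e}w_G(\mu).$$
\end{lemma}

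\begin{proof}
The sum on the left counts the commuting pairs $(x,y)\in\g\times\g$ with $\beta(x)\le e$. Call such a pair \emph{good} if $y(\ker x)\subseteq\im x$, that is, if $\Phi(y)\in C^0_G(x)$. There are $|G|\sum_{\beta(\mu)\le e}w_G(\mu)$ good pairs.

Take any of the pairs $(x,y)$. By $(\ast)$, for all but at most $n^2+n$ values of $\lambda\in\k^\sigma$, the matrix $x_\lambda=x+\lambda y$ satisfies $\beta(x_\lambda)\le e$ and has the generic rank of the pencil. Then $(x_\lambda,y)$ is good: if $v\in\ker x_\lambda$ and $yv\notin\im x_\lambda$, the matrix $x_\lambda+\tau y$ would have larger rank for an indeterminate $\tau$. The map $(x,y,\lambda)\mapsto(x_\lambda,y,\lambda)$ is injective, and the result follows when $|\k^\sigma|\ge4n^2$.
\end{proof}

The exponent which will appear in the count is
$$d(\mu)=\sum_r(\mu_r-1)+\sum_{r<r'}\min(\mu_r-2,\mu_{r'}).$$

\begin{lemma}\label{lem:comp}
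For every partition $\mu$ of $n$, we have $d(\mu)\le M(n,\beta(\mu))$.
\end{lemma}

\begin{proof}
The term $\min(\mu_r-2,\mu_{r'})$ falls short of $\mu_{r'}$ by $2$ if the two parts are equal, by $1$ if they differ by one, and by $0$ otherwise. Hence
$$d(\mu)=n+\beta(\mu)-\sum_{j\ge1}m_j^2-\sum_{j\ge1}m_jm_{j+1}.$$
Let $b=(\dots,\mu'_5,\mu'_3,\mu'_1,\mu'_2,\mu'_4,\dots)$. Then $c(b)=\beta(\mu)$ and $\sum b_i^2=n+2\beta(\mu)$. Padding $b$ with zeros at both ends, we find
$$\sum_ib_i^2-a(b)=\frac12\sum_i(b_i-b_{i+1})^2=\frac12\Big(m_1^2+\sum_{j\ge1}(m_j+m_{j+1})^2\Big).$$
Therefore $a(b)-c(b)=d(\mu)$.
\end{proof}

We shall split off a largest Jordan block in a way which is adapted to the flag $(V_i)$. The parameter $\delta$ in the next two lemmas is zero for the unitriangular group; it is needed only in Section~\ref{sec:classical}.

\begin{lemma}\label{lem:split}
Let $x\in\ut_n$ satisfy $x^j=0\ne x^{j-1}$, put $L=x^{j-1}V$, and let $p_1>p_2>\cdots$ be the indices $i$ with $L\cap V_i\ne L\cap V_{i-1}$. Let $\varphi$ be a non-zero linear combination of the coordinate functionals with indices $p_1,\dots,p_{\delta+1}$, where $\delta<\dim L$. Put $K=\bigcap_{r\ge0}\ker(\varphi x^r)$, and let $i_1$ be minimal with $V_{i_1}\not\subseteq K$. Then $V=K\oplus C$, where $C$ is a cyclic submodule of dimension $j$ with $x^{j-1}C\subseteq V_{i_1}$. Moreover, $L\cap V_{i_1}$ has codimension at most $\delta$ in $L$.
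\end{lemma}

\begin{proof}
The index $i_1$ is the smallest one which occurs in $\varphi$, and this gives the last assertion. Choose $v$ with $x^{j-1}v\in V_{i_1}\setminus V_{i_1-1}$. Then $\varphi(x^{j-1}v)\ne0$, so the matrix $(\varphi(x^{r+r'}v))_{0\le r,r'<j}$ is invertible. We may take for $C$ the submodule generated by $v$.
\end{proof}

Let $I$ and $J=\{i_1<\dots<i_j\}$ be disjoint sets of indices, and put $X=\k^I$ and $X_i=X\cap V_i$. Let $x'\in\ut_I$, and let $z\in\ut_J$ be a \emph{shift}; by this we mean that $ze_{i_r}$ is a non-zero multiple of $e_{i_{r-1}}$ for all $r\ge2$. Every cyclic element of $\ut_J$ is conjugate to a shift under $1+\ut_J$. A linear map $f\colon\k^J\to X$ is \emph{triangular} if $f(e_i)\in X_i$ for all $i\in J$. Put $\partial f=fz-x'f$, and define
$$\CH(z,x')=\frac{\{\partial f\colon\partial f\text{ is triangular and }f(e_{i_1})\in X_{i_1}\}}{\{\partial f\colon f\text{ is triangular}\}}.$$

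\begin{lemma}\label{lem:ext}
Suppose that $j\ge2$, that $x'^j=0$, and that $x'^{j-1}X\cap X_{i_1}$ has codimension at most $\delta$ in $x'^{j-1}X$. Then $\dim\CH(z,x')\le\dim\ker x'^{j-2}+\delta$.
\end{lemma}

\begin{proof}
Rescale the $e_{i_r}$ to a basis $u_1,\dots,u_j$ with $zu_r=u_{r-1}$. Let $T$ be the space of the maps $f$ which occur in the numerator, modulo the triangular maps. Then $\partial$ maps $T$ onto $\CH(z,x')$. Recording the vectors $v_r=f(u_r)$ identifies $T$ with the kernel of the endomorphism
$$(v_r)_{2\le r\le j}\longmapsto(v_{r-1}-x'v_r)_{2\le r\le j}\qquad(v_1=0)$$
of $\bigoplus_{r=2}^jX/X_{i_r}$. Modulo the image of this endomorphism, a vector $v$ in the $r$th summand is congruent to $x'v$ in the $(r-1)$th, for $r\ge3$. The cokernel is therefore a quotient of $X/X_{i_2}$, and so $\dim T\le\dim X-\dim X_{i_2}$.

The vectors $v\in X$ with $x'^{j-1}v\in X_{i_1}$ form a subspace of codimension at most $\delta$. Each of them defines an element $f\in T$ with $\partial f=0$, by the rule $f(u_r)=x'^{j-r}v$. Looking only at the component $r=2$, we see that these elements span a space of dimension at least $\rank x'^{j-2}-\delta-\dim X_{i_2}$. The result follows by subtraction.
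\end{proof}

\begin{proposition}\label{prop:classes}
If $G=\UT_n(\k)$, then $w_G(\mu)\le n!\,q^{d(\mu)}$ for every partition $\mu$ of $n$.
\end{proposition}

\begin{proof}
We use induction on $n$. If $\mu=(1^n)$, then $w_G(\mu)=1/|G|=q^{d(\mu)}$. Suppose that $j=\mu_1\ge2$, let $x$ have type $\mu$, and apply Lemma~\ref{lem:split} with $\delta=0$. After conjugating in $G$, we may assume that $K=\k^I$ is a coordinate subspace. Then the complement $J$ of $I$ has least element $i_1$, and we may also assume that
$$x=\begin{pmatrix}x'&h\\0&z\end{pmatrix}\quad\text{on }\k^I\oplus\k^J,$$
where $z$ is a shift and $x'$ is one of a fixed set of orbit representatives of type $\nu=(\mu_2,\mu_3,\dots)$. The submodule $C$ is the graph of a map $f\colon\k^J\to\k^I$ with $h=\partial f$ and $f(e_{i_1})\in X_{i_1}$. Conjugation by $\left(\begin{smallmatrix}1&g\\0&1\end{smallmatrix}\right)$, with $g$ triangular, adds $\partial g$ to $h$. Thus the orbit of $x$ is determined by $J$, $z$, $x'$ and the class of $h$ in $\CH=\CH(z,x')$.

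Let $\Gamma$ be the centraliser of $x'$ in $1+\ut_I$, and let $\Gamma^0$ be the kernel of its action on $S(x')$. The group $\Gamma$ acts on $\CH$, and classes in the same $\Gamma$-orbit give conjugate matrices $x$. Every element $y$ of the stabiliser $\Gamma_h$ of the class of $h$ lifts to an element $\left(\begin{smallmatrix}y&*\\0&1\end{smallmatrix}\right)$ of $C_G(x)$. Since $V=K\oplus C$ and $j\ge2$, the inclusion of $K$ induces an isomorphism $S(x')\cong S(x)$. Consequently,
\begin{equation}\label{eq:weight}
\omega(x)\le\frac{|\Gamma_h\cap\Gamma^0|}{|\Gamma_h|}\le|\Gamma:\Gamma_h|\,\omega(x').
\end{equation}
Summing over the $\Gamma$-orbits, we see that the triple $(J,z,x')$ contributes at most $|\CH|\,\omega(x')$ to $w_G(\mu)$. There are $\binom nj$ choices for $J$, and at most $q^{j-1}$ for $z$. By Lemma~\ref{lem:ext}, $\dim\CH\le\sum_{r\ge2}\min(j-2,\mu_r)$. Hence
$$w_G(\mu)\le\binom nj\,q^{d(\mu)-d(\nu)}\,w_{\UT_{n-j}(\k)}(\nu),$$
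and the induction is complete.
\end{proof}

\section{Character values}\label{sec:values}

We now prove the two facts which link the degree of a character to the classes counted above. The first produces a single non-zero value.

\begin{proposition}\label{prop:support}
If $\chi\in\irr(\UT_n(\k))$ and $\chi(1)\le q^e$, then $\chi(1+x)\ne0$ for some $x\in\ut_n$ with $\beta(x)\le e$.
\end{proposition}

\begin{proof}
We work in the Hall algebra of functions on isomorphism classes of modules. Its product $(f*g)(X)=\sum_{Y}f(Y)g(X/Y)$, where $Y$ runs over the submodules of $X$, is associative. Call $f$ \emph{integral} if, for every vector space $X$ and every $p$-subgroup $\Gamma$ of $\GL(X)$, the function $u\mapsto f(X,u-1)$ is a generalised character of $\Gamma$. A product of integral functions is integral, because each $\Gamma$-orbit of subspaces $Y$ contributes a generalised character induced from the stabiliser of $Y$.

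Let $z$ be an integer, and let $(X,x)$ be a module of dimension $m$. Put $H_z(X)=z^m$. Put $E_z(X)=(-z)^mq^{\binom m2}$ if $x=0$, and $E_z(X)=0$ otherwise. Both functions are integral, since they give multiples of the trivial character and of the regular character. If $r=\dim\ker x$, the $q$-binomial theorem yields
$$(E_z*H_t)(X)=t^{m-r}\prod_{i=0}^{r-1}(t-q^iz).$$
Taking $t=z$, we see that $H_z$ is the inverse of $E_z$. Taking $t=qz$, we see that $\Theta_z=E_z*H_{qz}$ vanishes on all non-cyclic modules. Moreover, $\Theta_z(X)=z^m\Theta_1(X)$ and $E_z=\Theta_z*E_{qz}$. Hence
$$E_1=\Theta_1*\Theta_q*\cdots*\Theta_{q^e}*E_{q^{e+1}}.$$

We expand this identity on $\UT_n(\k)$ according to the dimensions $\alpha=(\alpha_0,\dots,\alpha_{e+1})$ of the successive quotients. This expresses $(-1)^n$ times the regular character as $\sum_\alpha q^{\sum i\alpha_i}\psi_\alpha$, where each $\psi_\alpha$ is a generalised character. Since $q^{e+1}$ does not divide $\chi(1)$, there is an $\alpha$ with $\sum i\alpha_i\le e$ and $\langle\chi,\psi_\alpha\rangle\ne0$. In particular $\alpha_{e+1}=0$. Thus there is an $x$ with $\chi(1+x)\ne0$ such that $(V,x)$ has a filtration with cyclic quotients of dimensions $\alpha_0,\dots,\alpha_e$. By the left exactness of $\operatorname{Hom}$,
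$$n+2\beta(x)\le\sum_{i,i'}\min(\alpha_i,\alpha_{i'})\le n+2\sum_ii\alpha_i\le n+2e.\qedhere$$
\end{proof}

The second fact turns one non-zero value into many. It holds for arbitrary algebra groups, and for their fixed point subgroups.

\begin{theorem}\label{thm:mass}
For all $N$ and $D$ there is a constant $q_0$ with the following property. Assume \textup{(A)} or \textup{(B)}, with $\dim\CJ\le N$ and $q\ge q_0$. Let $\chi\in\irr(G)$, and let $F$ be a polynomial on $\CJ$ of degree at most $D$. If $\chi(\Phi(x))F(x)\ne0$ for some $x\in\g$, meaning that both factors are non-zero, then
$$\sum_{x\in\g,\ F(x)\ne0}|\chi(\Phi(x))|^2\ge\frac{|G|}2.$$
\end{theorem}

The rest of the section is devoted to the proof. We may regard $\CJ$ as a $\k^\sigma$-algebra, and replace $F$ by a suitable $\k^\sigma$-component. So we assume from now on that $\sigma$ is $\k$-linear. The word ``bounded'' will mean bounded in terms of $N$ and $D$. Fix a non-trivial additive character $\psi$ of $\k$, a prime $\ell\neq p$, and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$.

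In \cite{Saw}, a non-negative integer called its \emph{complexity} is attached to each $\ell$-adic complex on an affine space. We use the following properties, in which all bounds are independent of $\k$.
\begin{enumerate}
\item[(C1)] The complexity of a tensor product, or of an inverse or direct image under a polynomial map, is bounded in terms of the complexities of the given complexes, the dimensions, and the degree of the map \cite[Theorem~1.1]{Saw}.
\item[(C2)] If $\CM$ is a geometrically simple perverse sheaf on $\mathbb A^r_\k$ which is pure of weight zero, then its trace function satisfies $\sum_{x\in\k^r}|t_\CM(x)|^2=1+O(q^{-1/2})$. The implied constant depends only on $r$ and on the complexity of $\CM$ \cite[Theorem~1.2]{Saw}.
\item[(C3)] The complexity of a lisse sheaf of rank one on $\mathbb A^1$ is bounded in terms of its Swan conductor at infinity. (This follows from the definition and the Euler--Poincar\'e formula.)
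\end{enumerate}

Let $S$ be a vector space of bounded dimension. A function on $S$ is a \emph{phase} if it is the trace function of a lisse sheaf of rank one, finite order and bounded complexity. It is \emph{geometric} if it is a non-zero scalar multiple of $t_\CM$, where $\CM$ is as in (C2) and has bounded complexity. Phases are preserved by products, and by composition with polynomial maps of bounded degree. Geometric functions are preserved by:
\begin{enumerate}
\item[(G1)] multiplication by a phase;
\item[(G2)] composition with a linear surjection, or with a polynomial automorphism of bounded degree;
\item[(G3)] extension by zero from a linear subspace;
\item[(G4)] the partial Fourier transform $f(s,t)\mapsto\sum_{t\in\k}f(s,t)\psi(tu)$.
\end{enumerate}
Indeed, up to a shift and a twist, the corresponding functors preserve perversity, geometric simplicity and purity; for (G4), see \cite[Section~2]{KL}. The complexities are controlled by (C1) and (C3). We shall apply these operations only a bounded number of times.

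\begin{lemma}\label{lem:linear}
If $\CI$ is a subalgebra of $\CJ$ and $\tet$ is a linear character of $1+\CI$, then $x\mapsto\tet(1+x)$ is a phase on $\CI$.
\end{lemma}

\begin{proof}
Choose a basis $y_1,\dots,y_r$ of $\CI$ adapted to the powers of $\CI$. The map $(t_i)\mapsto\prod_i(1+t_iy_i)-1$ is a triangular polynomial isomorphism onto $\CI$, so its inverse has bounded degree. It is thus enough to show that each function $t\mapsto\tet(1+ty_i)$ is a phase on $\k$. This function has the form $t\mapsto\tet'(1+tZ)$ for a character $\tet'$ of the group $1+Z\k[Z]/(Z^{N+1})$. By class field theory, it is the trace function of a lisse sheaf of rank one and finite order on $\mathbb A^1$, with Swan conductor at most $N$ at infinity (see \cite{Kat}).
\end{proof}

The next proof follows the reduction used for algebra groups by Z.~Halasi \cite{Hal} and Boyarchenko \cite{Boy1}, and for involutive algebra groups by Andr\'e \cite{And2}; the point is that each step is a Fourier transform. It relies on the following form of \cite[Proposition~3.1]{Boy1}. If $m\ge2$, if $\tet$ is a $P$-invariant linear character of $1+\CJ^m$, and if $y\in\CJ^{m-1}$, then there is a linear functional $\lambda$ on $\CJ/\CJ^2$ such that
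\begin{equation}\label{eq:pairing}
\tet(ghg^{-1}h^{-1})=\psi\big(u\lambda(g-1)\big)
\end{equation}
for all $g\in P$, $u\in\k$ and $h\in1+uy+\CJ^m$.

Every $\chi\in\irr(G)$ is the Glauberman correspondent of a $\sigma$-invariant $\hchi\in\irr(P)$, and is a constituent of its restriction to $G$ \cite[Theorem~13.1]{Isa1}; in case (A), we put $\hchi=\chi$. We say that an ideal $\CI$ of $\CJ$ is \emph{scalar} if $1+\CI$ acts by scalars in a representation affording $\hchi$.

\begin{proposition}\label{prop:geometric}
Let $\chi\in\irr(G)$, let $\CI$ be a $\sigma$-invariant scalar ideal, and let $S$ be a linear complement of $\g\cap\CI$ in $\g$. Then the restriction of $\chi\circ\Phi$ to $S$ is geometric.
\end{proposition}

\begin{proof}
We use induction on $\dim\CJ$. Let $\tet$ be the linear character by which $1+\CI$ acts. If $s,s'\in\g$ are congruent modulo $\CI$, then
\begin{equation}\label{eq:change}
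\chi(\Phi(s'))=\chi(\Phi(s))\,\tet\big(\Phi(s)^{-1}\Phi(s')\big).
\end{equation}
By Lemma~\ref{lem:linear}, (G1) and (G2), the assertion for one pair $(\CI,S)$ implies it for every $\sigma$-invariant ideal contained in $\CI$, and for every choice of complement. A sum of scalar ideals is scalar. So we may assume that $\CI$ is the largest scalar ideal, and we are free to choose $S$.

If $\CI=\CJ$, there is nothing to prove. Otherwise, let $m\ge2$ be minimal with $\CJ^m\subseteq\CI$, and choose $y\in\CJ^{m-1}\setminus\CI$ with $y^\sigma=\epsilon y$, where $\epsilon=\pm1$; in case (A), take $\epsilon=1$. Then $\CY=\CI+\k y$ is a $\sigma$-invariant ideal. Let $\lambda$ be as in \eqref{eq:pairing}. It is non-zero because $\CY$ is not scalar. It vanishes on $\CY$ because $1+\CY$ acts by commuting operators. Since $\tet$ is $\sigma$-invariant, we have $\lambda(x^\sigma)=\epsilon\lambda(x)$. Thus $\CJ'=\ker\lambda$ is a $\sigma$-invariant ideal of codimension one. Put $\g'=\g\cap\CJ'$ and $G'=G\cap(1+\CJ')$.

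The constituents of $\hchi$ on $1+\CY$ are linear and form one $P$-orbit. In case (B) this orbit has odd size, so in both cases it contains a $\sigma$-invariant character $\eta$. By \eqref{eq:pairing}, the stabiliser of $\eta$ in $P$ is $1+\CJ'$. Let $\hxi\in\irr(1+\CJ')$ be the Clifford correspondent of $\hchi$ over $\eta$. It is $\sigma$-invariant, and $\CY$ is scalar for it. Let $\xi\in\irr(G')$ be its Glauberman correspondent. By \cite[Theorem~13.29]{Isa1}, $\chi$ is a constituent of $\xi^G$.

Suppose first that we are in case (B) with $\epsilon=-1$. Then $\g'=\g$ and $\g\cap\CY=\g\cap\CI$. Hence $\chi=\xi$, and we are done by induction.

Suppose now that $\epsilon=1$. Then $y\in\g$, and there is $x_0\in\g$ with $\lambda(x_0)=1$. The elements $g_t=\Phi(tx_0)$, for $t\in\k$, form a transversal of the normal subgroup $G'$ in $G$, and
$$\eta\big(g_t\Phi(uy)g_t^{-1}\big)=\psi(tu)\,\eta(\Phi(uy)).$$
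Therefore the $q$ conjugates of $\xi$ are distinct, and $\chi=\xi^G$. Let $S'$ be a complement of $\g\cap\CY$ in $\g'$, and take $S=S'\oplus\k y\oplus\k x_0$. On $S$, the function $\chi\circ\Phi$ vanishes outside $S'\oplus\k y$. For $s\in S'$ and $u\in\k$, we have
\begin{equation}\label{eq:fourier}
\chi\big(\Phi(s)\Phi(uy)\big)=\eta(\Phi(uy))\sum_{t\in\k}\xi\big(\Phi(g_tsg_t^{-1})\big)\,\psi(tu).
\end{equation}

Let $\pi_t(s)\in S'$ be congruent to $g_tsg_t^{-1}$ modulo $\CY$. Then $(s,t)\mapsto(\pi_t(s),t)$ is a polynomial automorphism of $S'\times\k$ of bounded degree. By \eqref{eq:change} applied to $\xi$, the function $\xi(\Phi(g_tsg_t^{-1}))$ is the product of $\xi(\Phi(\pi_t(s)))$ and a phase. So it is geometric on $S'\times\k$, by induction, (G1) and (G2). By (G4) and (G1), the function \eqref{eq:fourier} is geometric. Finally, $\Phi(s+uy)$ and $\Phi(s)\Phi(uy)$ differ by an element of $1+\CI$ which depends polynomially on $(s,u)$. The result follows from (G1) and (G3).
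\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Proposition~\ref{prop:geometric}, with $\CI=0$, gives $\chi\circ\Phi=\kappa\,t_\CM$ on $\g$. By (C2), we have $|G|=|\kappa|^2(1+O(q^{-1/2}))$, with a bounded implied constant.

The restriction of $\CM$ to the open set $F\ne0$ is non-zero by hypothesis, so it is again perverse, geometrically simple and pure of weight zero. Identify this open set with the closed subvariety $tF(x)=1$ of $\g\times\mathbb A^1$, and let $\CM'$ be the extension by zero of the restriction. Then $\CM'$ is the tensor product of the inverse image of $\CM$ with the inverse image of the skyscraper sheaf at $1$ under $(x,t)\mapsto tF(x)$. By (C1) it has bounded complexity. Applying (C2) to $\CM'$, we find that the sum in the theorem is also $|\kappa|^2(1+O(q^{-1/2}))$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We combine the two previous sections, in a form which will also serve for the classical groups.

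\begin{proposition}\label{prop:count}
Assume \textup{(A)} or \textup{(B)}, with $\CJ=\ut_n$. For large $q$, the number of $\chi\in\irr(G)$ such that $\chi(\Phi(x))\ne0$ for some $x\in\g$ with $\beta(x)\le e$ is at most $4\sum_{\beta(\mu)\le e}w_G(\mu)$.
\end{proposition}

\begin{proof}
By $(\ast)$ and Theorem~\ref{thm:mass}, each such character satisfies $\sum_{\beta(x)\le e}|\chi(\Phi(x))|^2\ge|G|/2$. By the second orthogonality relation,
$$\sum_{\chi\in\irr(G)}\ \sum_{\beta(x)\le e}|\chi(\Phi(x))|^2=\sum_{\beta(x)\le e}|C_G(x)|.$$
It remains to apply Lemma~\ref{lem:pairs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Proposition~\ref{prop:lower}. By Proposition~\ref{prop:support}, every irreducible character of degree at most $q^e$ is counted in Proposition~\ref{prop:count}. Hence, for large $q$, Proposition~\ref{prop:classes} gives
$$R_{n,e}(q)\le4\,n!\sum_{\beta(\mu)\le e}q^{d(\mu)}.$$
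By Lemma~\ref{lem:comp}, every exponent on the right is at most $M(n,e)$. The finitely many remaining values of $q$ are absorbed into $C_n$.
\end{proof}

\section{The classical groups}\label{sec:classical}

In this section $p$ is odd, $\CJ=\ut_n$, and $\sigma$ is one of the canonical involutions considered in \cite[Section~6]{AFN}. Thus $G=C_P(\sigma)$ is a Sylow $p$-subgroup of $Sp_n(\k)$, of $O^+_n(\k)$, of $O_n(\k)$ with $n$ odd, or of the unitary group $U_n(\k)$. We keep the notation $q=|\k|$, so that $|\k^\sigma|=q^{1/2}$ in the unitary case. In all cases $|G|=q^{n^2/4+O(n)}$.

The space $V$ carries a non-degenerate form which pairs $e_i$ only with $e_{i^*}$, where $i^*=n+1-i$. The group $G$ consists of the isometries in $P$, and $\g$ consists of the skew-adjoint elements of $\CJ$. If $I=I^*$, then $G_I$ and $\g_I$ denote the corresponding objects for $\k^I$.

\begin{theorem}\label{thm:classical}
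For large $q$, we have $\log_q\zeta_G(s)=\frac12\gamma(s)\,n^2+O(n^{5/3})$ for all $s\ge0$.
\end{theorem}

We need analogues of Propositions~\ref{prop:support} and~\ref{prop:classes}.

\begin{proposition}\label{prop:support2}
For large $q$, if $\chi\in\irr(G)$ and $\chi(1)\le q^{e/2}$, then $\chi(\Phi(x))\ne0$ for some $x\in\g$ with $\beta(x)\le e+2n$.
\end{proposition}

\begin{proof}
Let $\mathbf G$ be the corresponding connected classical group over $\k^\sigma$. Let $\Gamma$ be its group of rational points, let $W$ be its Weyl group, and put $q_1=|\k^\sigma|$. For a unipotent class $C$ of $\mathbf G$, let $d_C$ be the dimension of the variety of Borel subgroups which contain a given element of $C$. The Frobenius map acts on $W$ as an inner automorphism, so the rational maximal tori $T_w$ may be labelled by the conjugacy classes of $W$. Let $Q_w$ be the Green function of $T_w$, and put $Q_E=|W|^{-1}\sum_wE(w)Q_w$ for $E\in\irr(W)$.

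We use the following standard facts; see \cite[Section~24]{Lus}, \cite{DLM} and \cite[Section~2]{Gec}.
\begin{enumerate}
\item The class functions on $\Gamma$ with unipotent support have a basis, each member of which is attached to a unipotent class. If $Y$ is a closed union of unipotent classes, then the members attached to classes in $Y$ span the functions supported on $Y$.
\item Up to scalars, this basis contains the $Q_E$. Its other members are orthogonal to all the $Q_w$, and hence vanish at $1$.
\item $\langle Q_E,Q_w\rangle=E(w)/|T_w|$. If $Q_E$ is attached to $C$, then $Q_E(1)$ is an integer divisible by $q_1^{d_C}$.
\end{enumerate}

Suppose that $\chi$ vanishes on all the classes $C$ with $d_C\le d$. The remaining classes form a closed set. By (1), the induced character $\chi^\Gamma$ involves only basis elements attached to classes with $d_C>d$. Let $a_E$ be the coefficient of $Q_E$. Since $Q_w$ is the restriction of a generalised character to the unipotent elements, the number
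$$\sum_Ea_EE(w)=|T_w|\,\langle\chi^\Gamma,Q_w\rangle$$
is an integer for every $w$. Hence $|W|a_E\in\mathbb Z$. Now $|\Gamma:G|\chi(1)=\sum_Ea_EQ_E(1)$, and $|\Gamma:G|$ is prime to $p$. Thus $q_1^{d+1}$ divides $|W|\chi(1)$, and so $\chi(1)>q_1^d$ as soon as $q_1>|W|$.

The matrices $x$ and $\Phi(x)-1$ have the same Jordan type. Let $C$ be the class of $\Phi(x)$. In the unitary case $d_C=\beta(x)$, and we take $d=e$. In the other cases, the usual formulae for centraliser dimensions \cite[Chapter~IV]{SS} give $d_C\ge\beta(x)/2-n/4$, and we take $d=\lceil e/2\rceil$.
\end{proof}

\begin{proposition}\label{prop:classes2}
For large $q$, we have $w_G(\mu)\le q^{d(\mu)/2+O(n^{5/3})}$ for every partition $\mu$ of $n$.
\end{proposition}

\begin{proof}
We write $w(\nu)$ for the weighted count in a group $G_I$ of the appropriate size. Let $x\in\g$ have type $\mu$, with $j=\mu_1\ge2$. We shall choose a non-zero, totally isotropic, cyclic submodule $Z$, and pass to $Z^\perp/Z$.

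We first describe the reduction for any such $Z$. By the Bruhat decomposition, we may conjugate in $G$ so that $Z=\k^{J^*}$ and $Z^\perp=\k^{J^*}\oplus\k^I$, where $J$, $J^*$ and $I$ partition the set of indices. Then $x$ is determined by four components:
$$z\in\ut_J,\qquad x'\in\g_I,\qquad h\colon\k^J\to\k^I,\qquad h_0\colon\k^J\to\k^{J^*}.$$
We may assume that $z$ is a shift, and that $x'$ is one of a fixed set of orbit representatives.

Let $N$ be the subgroup of $G$ which acts trivially on $Z$ and on $Z^\perp/Z$. Conjugation by $N$ changes $h$ by an arbitrary $\partial g$ with $g$ triangular. If $g_0\in\g$ is supported on the same block as $h_0$, then conjugation by $1+g_0$ only adds $g_0x-xg_0$ to $h_0$. The map $g_0\mapsto g_0x-xg_0$ is an additive endomorphism of the group of all such $g_0$. Its kernel consists of module homomorphisms $V/Z^\perp\to Z$, so its cokernel has order at most $q^{|J|}$. Thus each class of $h$ accounts for at most $q^{|J|}$ orbits of $N$. As in Proposition~\ref{prop:classes}, the group $\Gamma=C_{G_I}(x')$ acts on the set of $N$-orbits, and the stabiliser $\Gamma_h$ of the orbit of $x$ lifts to $C_G(x)$. We now distinguish two cases.

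\smallskip
\emph{Case 1: $m_j>2j$.} Apply Lemma~\ref{lem:split} with $\delta=2j$, and put $Z=K^\perp$. This submodule is generated by the vector $v$ which represents $\varphi$, and it is totally isotropic if $(x^rv,v)=0$ for $0\le r<j$. Over $\k^\sigma$, these are homogeneous quadratic equations in the $2j+1$ coefficients of $\varphi$, and there are more than twice as many unknowns as equations. By Chevalley's Theorem, a non-zero solution $\varphi$ exists.

Since $x^j=0$ and $Z$ is cyclic of dimension $j$, it is a direct summand of $K$. Hence the type $\nu$ of $x'$ is obtained from $\mu$ by deleting two parts $j$, and there are natural isomorphisms $S(x')\cong S(x|_K)\cong S(x)$. So \eqref{eq:weight} holds. The image of $C$ in $V/Z$ shows that the class of $h$ lies in $\CH(z,x')$, and Lemma~\ref{lem:ext} applies with $\delta=2j$. Counting the choices of $J$, $z$, $h$ and $h_0$, we obtain
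\begin{equation}\label{eq:fine}
w(\mu)\le2^n\,q^{4j+\sum_{r\ge3}\min(j-2,\mu_r)}\,w(\nu).
\end{equation}

\smallskip
\emph{Case 2: $m_j\le2j$.} By \cite[Chapter~IV]{SS}, there is an orthogonal decomposition of modules $V=V'\oplus V''$ of one of two kinds. Either $V'$ is the sum of two totally isotropic cyclic submodules of dimension $j$, and we let $Z$ be one of them; or $V'$ is cyclic of dimension $j$, and we put $Z=x^{\lceil j/2\rceil}V'$. In both situations $Z^\perp/Z=D\oplus V''$ with $\dim D\le1$. The type $\nu$ of $x'$ is obtained from $\mu$ by deleting two parts $j$, or by replacing one part $j$ by its residue modulo $2$.

The endomorphism $\partial$ of the space of triangular maps has a kernel of order at most $q^n$, because this kernel consists of homomorphisms from a cyclic module. So there are at most $q^n$ classes of $h$. Moreover, $S(x')=D\oplus S(x|_{V''})$. An element of $C^0_G(x)$ which preserves $Z$ acts as the identity on the second summand modulo $D$. Such elements therefore induce at most $q^{2n}$ operators on $S(x')$, and \eqref{eq:weight} holds with an extra factor $q^{2n}$. We obtain
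\begin{equation}\label{eq:crude}
w(\mu)\le2^nq^{5n}\sum_\nu w(\nu),
\end{equation}
where the sum has at most two terms.

\smallskip
We iterate \eqref{eq:fine} and \eqref{eq:crude} until we reach a type $(1^m)$. Then $m\ge m_1$, and $w(1^m)=q^{-m^2/4+O(n)}$. The number of uses of \eqref{eq:crude} is at most $\sum_j\min(m_j,2j)=O(n^{2/3})$. These steps contribute $O(n^{5/3})$ to the exponent. They also create $O(n^{2/3})$ new parts equal to $1$, which add a total of $O(n^{5/3})$ to the exponents in \eqref{eq:fine}. The terms $4j$ add up to $O(n)$. Apart from all this, a use of \eqref{eq:fine} which deletes the parts $\mu_r=\mu_{r+1}$ contributes
$$\sum_{r'>r+1}\min(\mu_r-2,\mu_{r'})\le\frac12\sum_{i=r}^{r+1}\ \sum_{r'>i}\min(\mu_i-2,\mu_{r'}).$$
In the definition of $d(\mu)$, the terms with $\mu_r\ge2$ are non-negative, and those with $\mu_r=1$ add up to $-\binom{m_1}2$. The total exponent is therefore at most $d(\mu)/2+O(n^{5/3})$. The powers of $2$ are absorbed for large $q$.
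\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Since $\zeta_G$ is non-increasing and at least $1$, it is enough to prove the upper bound for $0\le s\le1$ and the lower bound for $0\le s<1$. By Propositions~\ref{prop:support2}, \ref{prop:count} and~\ref{prop:classes2}, together with Lemma~\ref{lem:comp} and \eqref{eq:Mbound}, the number of $\chi\in\irr(G)$ with $q^{(e-1)/2}<\chi(1)\le q^{e/2}$ is at most
$$q^{M(n,e+2n)/2+O(n^{5/3})}\le q^{\gamma(s)n^2/2+se/2+O(n^{5/3})}.$$
Summing over $0\le e\le n^2$ gives the upper bound.

For the lower bound, suppose first that $n$ is even. Let $b$ be a palindromic maximiser of $Q_s$. Take the non-zero numbers $2\lfloor nb_i/2\rfloor$, and append equally many parts $1$ at both ends, to obtain a palindromic composition $B$ of $n$. Then $a(B)-(1+s)c(B)\ge\gamma(s)n^2-4n$, and $\mathfrak n_B$ is $\sigma$-invariant. The involution permutes the matrix positions, fixing at most $n$ of them. Hence the normal subgroup $G\cap(1+\mathfrak n_B)$ has index $q^{c(B)/2+O(n)}$ in $G$. It maps onto the group of fixed points in $\mathfrak n_B/\mathfrak n_B^2$, which has order $q^{a(B)/2+O(n)}$. The argument of Proposition~\ref{prop:lower} now gives $\zeta_G(s)\ge q^{\gamma(s)n^2/2-O(n)}$.

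For any subgroup $H$ of $G$, Frobenius reciprocity gives
\begin{equation}\label{eq:index}
|G:H|^{-1-s}\zeta_H(s)\le\zeta_G(s)\le|G:H|\,\zeta_H(s).
\end{equation}
If $n$ is odd, we apply this to $H=G_I$, where $I$ omits the middle index. This subgroup has index at most $q^n$, and the theorem follows.
\end{proof}

\begin{remark}
Theorem~\ref{thm:classical} also holds for $O^-_{2m+2}(\k)$. Indeed, a Sylow $p$-subgroup of this group contains one of $O_{2m+1}(\k)$ with index $q^m$, so that \eqref{eq:index} applies.
\end{remark}

\end{document}
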